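\documentclass{scrartcl}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\D}{\mathcal D}\newcommand{\ri}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\mm}{\mathfrak m}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\BC}{\mathcal{BC}}
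\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sym}{Sym}

\title{Hecke eigensheaves for $\GL_2$ on the Fargues--Fontaine curve at $\ell=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be any finite extension of $\Q_p$, with $p$ odd. We show that every irreducible two-dimensional mod $p$ Galois representation of $E$ is the eigenvalue of a nonzero Hecke eigensheaf with $\ri^+/p$-coefficients on $\Bun_2$. This is the existence part of Fargues' conjecture for $\GL_2$ at $\ell=p$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Hecke eigensheaves with $p$-torsion coefficients}

Let $p$ be an odd prime, let $E/\Q_p$ be an extension of degree $d$, and let $\Gamma$ be its absolute Galois group. Fargues \cite{Far} conjectured that an irreducible $n$-dimensional $\ell$-adic representation of $\Gamma$ is the eigenvalue of a Hecke eigensheaf on the stack $\Bun_n$ of vector bundles on the Fargues--Fontaine curve of $E$. For $\ell\neq p$ this is known \cite{FS,AL}.

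For $\ell=p$, the necessary six functors were constructed by Mann \cite{Man} and by Ansch\"utz, Le Bras and Mann \cite{ALM}. A $p$-adic version of the Fargues--Scholze program is one of the motivations of \cite{ALM}, where Hecke functors are defined and the existence of a spectral action is raised as a question. The first thing such a program must produce is an eigensheaf for each irreducible parameter. We construct these for $n=2$. Two examples indicate what to expect.

\begin{example}\label{ex:one}
Let $X=\mathrm{Div}^1_E$ be the space of degree one divisors. The map $X\to\Bun_1$, $x\mapsto\ri(x)$, classifies the Lubin--Tate $E^\times$-torsor. So a character of $E^\times$ defines a rank one sheaf on $\Bun_1$, and this is an eigensheaf for the corresponding character of the Weil group. Here $\ell=p$ causes no difficulty.
\end{example}

\begin{example}
For $\ell\ne p$, eigensheaves with irreducible eigenvalue live on the semistable locus. The proof uses that positive Banach--Colmez spaces act trivially on $\ell$-adic sheaves, which fails for $\ell=p$ \cite[\S6.3]{ALM}. A better model is a projective curve of genus $g$. There, Drinfeld's eigensheaves \cite{Dri} vanish on bundles whose two slopes differ by more than $2g-2$. The mod $p$ Euler characteristic of $\Gamma$ is $-d$, so $d$ should play the role of $2g-2$.
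\end{example}

\subsection{Main results}

Put $k=\overline\F_p$ and $C=\mathbb C_p$. For a small v-stack $Y$ over $k$, let $\D(Y)$ be the category of discrete complexes of almost $\ri^+/p$-modules on $Y\times\Spd C$. A \emph{sheaf} is an object concentrated in degree $0$. Write $\Bun=\Bun_2$. The \emph{gap} of $\ri(a)\oplus\ri(b)$ is $|a-b|$, and we give stable bundles gap $-1$.

The Hecke stack classifies inclusions $\cE\subset\cE'$ of colength one at a point $x\in X$, called the leg. Let $h$ and $h'$ send such an inclusion to $(\cE,x)$ and to $\cE'$. The standard Hecke operator is
\[
 T=h_*h'^*[1]\colon\D(\Bun)\to\D(\Bun\times X).
\]
The object $T^2A\in\D(\Bun\times X^2)$ has a symmetry $s$ exchanging the legs (Proposition~\ref{fusion}). Following \cite{FGV}, a \emph{Hecke eigensheaf} with eigenvalue $\rho\colon\Gamma\to\GL_2(R)$ is an $R$-module $\cA$ in $\D(\Bun)$ with an isomorphism
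\[
 T\cA\cong\rho\otimes_R\cA,
\]
such that the resulting isomorphism $T^2\cA\cong(\rho\boxtimes_R\rho)\otimes_R\cA$ takes $s$ to the exchange of the two factors $\rho$.

\begin{theorem}\label{main}
Let $\tau\colon\Gamma\to\GL_2(k)$ be irreducible. Let $\rho_\tau\colon\Gamma\to\GL_2(R_\tau)$ be its universal deformation to complete local $k$-algebras. There is a sheaf $\cA$ on $\Bun$, with a locally nilpotent action of $R_\tau$, with the following properties.
\begin{enumerate}[(i)]
\item $\cA$ is a Hecke eigensheaf with eigenvalue $\rho_\tau$.
\item $\cA$ is suave (that is, universally locally acyclic) over $\Spd C$.
\item $\cA$ vanishes on all bundles of gap $>d$.
\item Its stalks at $\ri^2$ and $\ri(-1/2)$ are $\pi\otimes_k\ri_C/p$ and $\pi_D\otimes_k\ri_C/p$. Here $\pi$ and $\pi_D$ are nonzero admissible representations of $\GL_2(E)$ and of the units of the quaternion division algebra over $E$.
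\item $k\otimes^L_{R_\tau}\cA$ is a nonzero Hecke eigensheaf with eigenvalue $\tau$. It is bounded and suave if $\tau\not\cong\tau(1)$.
\end{enumerate}
\end{theorem}

There is no condition on the ramification of $E$ and no genericity condition on $\tau$. The sheaf $\cA$ lifts to $\ri^+/p^n$-coefficients for all $n$ (Proposition~\ref{lift}).

The theorem follows from a purely local statement. Let $\Bun^m_{\le g}$ be the open substack of bundles of degree $m$ and gap at most $g$. Put $R=\prod_\tau R_\tau$ and $\rho=(\rho_\tau)$, where $\tau$ runs over all irreducible two-dimensional representations.

\begin{theorem}\label{local}
Let $\cF$ be a sheaf on $\Bun^d_{\le d}$. Assume that, on $\Bun^{d-1}_{\le d-1}\times X$, the complex $T\cF$ comes from a sheaf on $\Bun^{d-1}_{\le d-1}$ with a smooth $\Gamma$-action in which no character occurs as a subquotient. Then the extension by zero of $\cF$ is the degree $d$ component of a Hecke eigensheaf with eigenvalue $\rho$. This eigensheaf is a sheaf, vanishes in gap $>d$, and is suave if $\cF$ is.
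\end{theorem}

We apply this to a sheaf coming from the Igusa stack of a unitary Shimura variety of signature $(1,1)^d$. That Igusa stack lies over precisely $\Bun^d_{\le d}$. The Shimura variety controls $T^r\cF$ for $r\le d$, on open substacks which shrink as $r$ grows. Theorem~\ref{local} gives control of $T^r$ for every $r$ on all of $\Bun$, so in particular for non-minuscule modifications.

The main point is to show that extension by zero creates no error term in gap $d+1$. The unipotent automorphisms of such a bundle act trivially on every sheaf. We deduce that the error term depends on the leg only through class field theory. The symmetry of $T^2$ then separates it from the non-abelian part and forces it to vanish.

\begin{remark}[Related work]
Scholze's functor \cite{Sch18} is the restriction of $T$ to two semistable strata. Hansen and Mann \cite{HaM} studied it through suave sheaves on classifying stacks. Dotto, Emerton and Gee \cite{DEG} establish a categorical correspondence for representations of $\GL_2(\Q_p)$; see \cite{BHH} for the situation when $E\neq\Q_p$. We know of no earlier eigensheaf on $\Bun_2$ at $\ell=p$ with irreducible eigenvalue, even for $E=\Q_p$.

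Separating the legs of a Shimura variety is the idea behind the results on the local plectic conjecture for $\ell\ne p$ in \cite{LH,DvHKZ2}. For $\ell=p$, Jiang and Pan \cite{JP} construct plectic actions on locally analytic completed cohomology of Hilbert modular varieties. Our Lemma~\ref{algebra} is a rank two form of V.~Lafforgue's use of fusion \cite{Laf}. The Fourier decomposition in Lemma~\ref{trivial} is the one Howe \cite{How} uses for $p$-adic modular forms.
\end{remark}

\begin{remark}[What is not proved]
We do not prove uniqueness of the eigensheaf, we do not construct a spectral action, and we do not treat $n>2$. For $n>2$ the expected support of an eigensheaf is larger than the image of any Igusa stack. The eigenvalues of the Igusa sheaf are compared with the global Galois representation only up to a twist and an automorphism of $E$. This is enough for Theorem~\ref{main}.
\end{remark}

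\paragraph{Plan of the paper.}
Section~\ref{s2} contains the results we need about sheaves on $X$ and on Banach--Colmez spaces. Section~\ref{s3} constructs the symmetry $s$ and gives a criterion for being an eigensheaf. Theorem~\ref{local} is proved in Section~\ref{s4}, and Theorem~\ref{main} in Section~\ref{s5}.

\paragraph{Notations and conventions.}
We write $\Lambda=\ri^+/p$ and identify $\ri_C/p$ with $\ri_{C^\flat}/\varpi$, where $\varpi=p^\flat$. All v-stacks are tacitly base changed to $\Spd C$. A geometric point is a map from $\Spa(C',\ri_{C'})$ with $C'/C^\flat$ algebraically closed. All functors are derived. Smoothness means cohomological smoothness for $\Lambda$. We write $W\subset\Gamma$ for the Weil group, and we fix a point $y\in X(C^\flat)$. An $R$-module is a direct sum of locally nilpotent $R_\tau$-modules.

\section{Sheaves on $\mathrm{Div}^1$ and on Banach--Colmez spaces}\label{s2}

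\subsection{Recollections}\label{recall}

The category $\D(Y)$ is a full subcategory of Mann's category $\D_\square(Y)$ of solid almost $\Lambda$-modules. We use the following facts.

\begin{enumerate}[(a)]
\item $\D(-)$ is a v-sheaf whose value on a totally disconnected $\Spa(A,A^+)$ is the derived category of almost $A^+/\varpi$-modules \cite[\S3.2]{Man}. Pullbacks between such spaces are flat \cite[Proposition 7.23]{Sch17}. So $\D(Y)$ has a $t$-structure for which pullbacks are exact, and stalks at geometric points are conservative.

\item All proper maps below are lpbc in the sense of \cite[\S3.2]{ALM}. Pushforward along them preserves discrete objects and colimits, and satisfies base change and the projection formula \cite[\S\S3.3--3.6]{Man}.

\item If $j$ is a partially proper open immersion with closed complement $i$, there is an excision triangle $j_!j^*\to\mathrm{id}\to i_*i^*$, both in $\D$ and in $\D_\square$. Indeed, over a totally disconnected base, $j$ is a filtered union of open and closed immersions. This applies to the Harder--Narasimhan stratification.

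\item The maps $\PP^1_{\Q_p}\to\Spd\Q_p$ and $X\to\Spd k$ are proper and smooth; see \cite[Theorem 3.10.17]{Man} and the proof of \cite[Theorem 4.5.1]{ALM}. The $!$-functors exist for $\Bun\to\Spd k$ \cite[\S6.3]{ALM}. Suave objects are stable under retracts, cones, smooth pullback and proper pushforward. Smoothness can be checked on a smooth cover of the source \cite[\S\S4.4--4.5]{HM}.

\item If $f$ is proper and smooth, then the $R^if_*\F_p$ are finite local systems and $f_*\Lambda=Rf_*\F_p\otimes\Lambda$ \cite[Theorem 3.9.23, Corollary 3.9.24]{Man}. The first assertion holds for any local system of finite abelian $p$-groups in place of $\F_p$.

\item Over any geometric point, $\pi_1(X^r)=\Gamma^r$. This is Drinfeld's lemma \cite[\S16.3]{SW}.
\end{enumerate}

\subsection{Lisse objects}

Let $S$ be a small v-stack. A sheaf on $S$ with a smooth action of $\Gamma^r$ defines a sheaf on $S\times X^r$.

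\begin{definition}
An object of $\D(S\times X^r)$ is \emph{lisse} if its cohomology sheaves arise in this way. An object of $\D(S\times X)$ is \emph{nonabelian} if it is lisse and no character of $\Gamma$ occurs as a subquotient of its cohomology sheaves.
\end{definition}

\begin{lemma}\label{lisse}
The functor from sheaves on $S$ with smooth $\Gamma$-action to sheaves on $S\times X$ is fully faithful. Lisse objects are stable under cones, retracts, filtered colimits, and proper pushforward and extension by zero in $S$. Being lisse can be checked at geometric points of $S$. The same holds for nonabelian objects.
\end{lemma}

\begin{proof}
Let $\widetilde X$ be the universal cover of $X$, and let $f\colon S\times\widetilde X\to S$ be the projection. Apply (e) and (f) to the finite covers of $X$ and use the projection formula. For every sheaf $M$ on $S$ we get $H^0f_*f^*M=M$ and $H^1f_*f^*M=0$. So $f^*$ is fully faithful on sheaves, and its image is closed under extensions. A sheaf $N$ lies in this image if and only if $f^*H^0f_*N\to N$ is an isomorphism. All assertions now follow from (a)--(c).
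\end{proof}

In particular, a sheaf on $S\times X^2$ which is lisse in each variable is lisse. Indeed, restrict it to $x_2=y$. By full faithfulness the two actions of $\Gamma$ commute.

\subsection{Two computations on perfectoid discs}

In this subsection we work over a geometric point $C'$. For an almost $\ri_{C'}/\varpi$-module $M$, let $M_*$ be its module of almost elements.

\begin{lemma}\label{disc}
The sections of $M$ on the perfectoid open polydisc with coordinates $t_1,\dots,t_n$ are almost isomorphic to
\[
 \varprojlim_N M_*\otimes_kk[t_1^{1/p^\infty},\dots,t_n^{1/p^\infty}]/(t_1^N,\dots,t_n^N).
\]
For $n=1$ the same holds on the punctured disc.
\end{lemma}

\begin{proof}
Exhaust the space by closed polydiscs, respectively annuli. On each of them $\ri^+/\varpi$ is almost free on the monomials, rescaled to have norm one. In this basis restriction is multiplication by powers of $\varpi$. For a negative exponent these powers are unbounded, so that coefficient of a global section is zero. For the other exponents the limit is $M_*$. On each member of the exhaustion, any $\varpi^\epsilon$ kills all but finitely many coefficients. Letting the outer radius tend to $1$, we see that $\varpi^\epsilon$ kills all but finitely many of the limiting coefficients in any bounded range of exponents. This is the claim.
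\end{proof}

Since $X=\Spd\mathbb C_p/W$, a smooth representation $V$ of $W$ on an almost $\ri_{C'}/\varpi$-module defines a sheaf $\underline V$ on $X$.

\begin{lemma}\label{weil}
We have $H^0(X,\underline V)=V^W$. If $V'$ is a smooth representation of $\Gamma$, then $\Hom(\underline{V'},\underline V)=\Hom_W(V',V)$.
\end{lemma}

\begin{proof}
As $X$ is qcqs, we may assume that the inertia group of some finite extension $E'$ acts trivially on $V$. It then suffices to show that a constant sheaf $M$ has only constant sections on $\Spd\breve E'\times\Spa C'$. By Lubin--Tate theory this space is the quotient of the punctured perfectoid disc by $\ri_{E'}^\times$. This group acts through $k$-automorphisms of $k[[t^{1/p^\infty}]]$, with invariants $k$. Now apply Lemma~\ref{disc} and expand in a $k$-basis of $M_*$. For the second assertion, present $V'$ by sums of finite-dimensional $k$-representations tensored with $\ri_{C'}/\varpi$, and dualize these.
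\end{proof}

Let $\mathsf T=E^\times\times E^\times$. A $\mathsf T$-equivariant sheaf on $X$ can be twisted by the Lubin--Tate torsor along any cocharacter $E^\times\to\mathsf T$. We call it \emph{toral} if it becomes constant after such a twist and a Tate twist.

\begin{corollary}\label{orth}
Let $N$ be a toral sheaf and $P$ a nonabelian sheaf on $X$. Every map $P\to N$ is zero. If $P$ is $\mathsf T$-equivariant, every $\mathsf T$-equivariant map $N\to P$ is zero.
\end{corollary}

\begin{proof}
The commutator subgroup of $W$ acts trivially on the representation defining $N$. It has no invariants and no coinvariants on the one defining $P$. So the first claim follows from Lemma~\ref{weil}. For the second, twist both sheaves so that $N$ is constant. This does not change the action of the commutator subgroup, so the twist of $P$ has no global sections.
\end{proof}

The next lemma is where the bound $d$ comes from.

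\begin{lemma}\label{trivial}
The group $\BC(\ri(d+1))$ acts trivially on every sheaf on its classifying stack.
\end{lemma}

\begin{proof}
Let $M$ be such a sheaf. By (a), it is enough to show that $C'$-points act trivially, for all $C'$. Two sections of $\ri(1)$ with different zeros give an exact sequence
\[
 0\to\ri(d-1)\to\ri(d)^2\to\ri(d+1)\to0,
\]
which is exact on global sections. Push it forward to the curve of $\Q_p$. There $\ri(m)$ becomes semistable of slope $m/d$. In particular $U=\BC(\ri(d)^2)$ is a product of $2d$ copies of the universal cover of $\mu_{p^\infty}$.

Let $\Xi\cong\Q_p^{2d}$ be the space of maps from the middle term to $\ri(1)$ on the curve of $\Q_p$. We view its elements as characters of $U$. Let $\Xi_0\subset\Xi$ be a lattice. Then $U$ is a perfectoid polydisc with coordinate ring $\varprojlim_jk[\Xi/p^j\Xi_0]$. By Lemma~\ref{disc}, the action of $U$ gives compatible gradings of $M$ by the groups $\Xi/p^j\Xi_0$. Thus $M$ is the module of compactly supported sections of a sheaf on $\Xi$. The stalk $M_\xi$ is a quotient of $M$ on which $u\in U(C')$ acts by $\xi(u)$.

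Let $\xi\ne0$. Since $(d+1)/d>1$, the map $\xi$ does not factor through the third term. As $\ri(d-1)$ is globally generated, $\xi(u)\ne1$ for some $u\in H^0(\ri(d-1))$. All $u/p^j$ act trivially on $M$, so $M_\xi$ is killed by $(\xi(u)-1)^{1/p^j}$ for every $j$. Hence $M_\xi$ is almost zero. So the sheaf on $\Xi$ is supported at $0$, and the action is trivial.
\end{proof}

\section{Hecke operators and fusion}\label{s3}

We allow an auxiliary factor $S$, so that $T\colon\D(\Bun\times S)\to\D(\Bun\times X\times S)$. We write $T_y$ for the restriction of $T$ to the leg $y$. Let $t$ be the automorphism $\cE\mapsto\cE(1)$ of $\Bun$. It commutes with $T$.

\subsection{Modifications}\label{modif}

The modifications $\cE'\supset\cE$ at $x$ form a projective line. Over a geometric point they depend on the gap $g$ of $\cE$ as follows.
\begin{itemize}
\item If $g=-1$, they all have gap $0$.
\item If $g=0$, they have gap $1$ on $\PP^1(E)$ and gap $-1$ elsewhere.
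\item If $g\ge1$, write $\cE=L_+\oplus L_-$ with $\deg L_+>\deg L_-$. The \emph{special} modification $L_+(x)\oplus L_-$ has gap $g+1$. The others form an affine line. They are extensions of $L_-(x)$ by $L_+$, and have gap $g-1$.
\end{itemize}
In the last case $\mathsf T=\Aut L_+\times\Aut L_-$ acts on the whole picture, and $\Aut\cE=\BC(\ri(g))\rtimes\mathsf T$. By Lemma~\ref{trivial}, a sheaf on the stratum of gap $d+1$ depends only on the pair $(L_+,L_-)$ of graded pieces.

\begin{remark}\label{minus}
Let $N$ be a sheaf whose support has minimal gap $g\ge1$. Then the support of $H^{-1}(T_yN)$ has minimal gap $g-1$. Indeed, its stalk there is the stalk of $N$ at the special modification if $g\geq2$, and the module of sections of $N$ on $\PP^1(E)$ if $g=1$.
\end{remark}

\subsection{Fusion}

The object $T^2A$ is computed on chains $\cE\subset\cE_1\subset\cE_2$ with legs $x_1,x_2$. We call $x_2$ the inner leg. Let $\sigma$ exchange the factors of $X^2$, and let $\Delta$ be the diagonal.

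\begin{proposition}\label{fusion}
There is a natural isomorphism $s\colon\sigma^*T^2A\to T^2A$ extending the evident one on $X^2\setminus\Delta$. On $\Delta$ it is an involution, whose $(-1)$-eigenspace is
\[
 T^-A=\big((\cE,x)\mapsto\cE(x)\big)^*A\,(-1).
\]
In particular $t^*A$ is a direct summand of $T_y^2A$. The same holds for \'etale $\Z/p^n$-sheaves.
\end{proposition}

\begin{proof}
Let $Q$ classify $x_1,x_2$ and an inclusion $\cE\subset\cE_2$ whose determinant has divisor $x_1+x_2$. Let $Z\subset Q$ be the closed locus where $x_1=x_2$ and $\cE_2=\cE(x_1)$. Let $m\colon\widetilde Q\to Q$ classify intermediate bundles $\cE_1$ with $\cE_1/\cE$ at $x_1$. Let $m'\colon\widetilde Q'\to Q$ classify those $\cE'_1$ with $\cE'_1/\cE$ at $x_2$. Both maps are proper, are isomorphisms outside $Z$, and are $\PP^1$-bundles over $Z$. The kernels of $T^2$ and $\sigma^*T^2$ are $K=m_*\Lambda$ and $K'=m'_*\Lambda$, shifted by $2$.

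Consider the following line bundles on the divisor $x_2$:
\[
 \lambda=(\cE_2/\cE_1)(-x_1)\ \text{ on }\widetilde Q,\qquad
 \lambda'=\cE_1'/\cE\ \text{ on }\widetilde Q'.
\]
Outside $Z$, the inclusion $\cE_2(-x_1)\subset\cE'_1$ induces an isomorphism $\lambda\cong\lambda'$. On the fibres over $Z$ they have degrees $1$ and $-1$. The unit and their first Chern classes define maps
\[
 K\longleftarrow\Lambda\oplus\Lambda(-1)[-2]\longrightarrow K',
\]
with the Tate twist taken along $x_2$. Both maps are isomorphisms over $Z$, and they agree outside $Z$. So their fibres are extended by zero from $Q\setminus Z$, and are identified compatibly with the maps to the middle term. Passing to cones gives $s\colon K'\cong K$.

Over $\Delta$ we have $\widetilde Q=\widetilde Q'$. The cohomology sheaves of $K$ there are $H^0=\Lambda$ and $H^2=\Lambda_Z(-1)$. By the degree computation, $s$ acts on them by $1$ and $-1$. So $s+1$ factors through $H^0=\tau^{\le0}K$, on which $s-1$ vanishes. Hence $s^2=1$. As $p$ is odd, $K$ splits over $\Delta$, with $(-1)$-eigenspace $\Lambda_Z(-1)[-2]$. The proof for $\Z/p^n$ is the same.
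\end{proof}

The group $E^\times$ acts on every object of $\D(\Bun\times S)$ through scalar automorphisms of bundles, and this action commutes with all morphisms. By Example~\ref{ex:one}, $T^-A$ is the twist of $t^*A(-1)$ by the Lubin--Tate torsor along this action.

\begin{corollary}\label{propagate}
Let $N\ge0$ and $B\in\D(\Bun^N\times X)$. If $T_y^NB$ is nonabelian (respectively zero) in gap $0$, then $B$ is nonabelian (respectively zero) in gap $\le N$.
\end{corollary}

\begin{proof}
We show by induction on $g$ that $T_y^jB$ has the property in gap $g$, whenever $j+g\le N$ and $j+g\equiv N\bmod2$. For $g=0$ it is, up to $t$, a summand of $T_y^NB$. For $g=-1$ and $j\ge1$ the claim follows from the case $g=0$, and $j=0$ is a summand of $j=2$.

Let $g\ge1$. Compute $T_y^{j+1}B$ at a bundle of gap $g-1$ by excision. The open part only involves $T^j_yB$ in gap $g-2$, so the closed part has the property. For $g\ge2$ the closed part is the stalk we want. For $g=1$ it is the cohomology of the profinite set $\PP^1(E)$, and the stalk is a filtered colimit of direct summands of it.
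\end{proof}

\subsection{A criterion for eigensheaves}

\begin{lemma}\label{algebra}
Let $H$ be either a sheaf with a smooth action of $\Gamma\times\Gamma$, or a finite-dimensional continuous $\overline\Q_p$-representation of $\Gamma\times\Gamma$. Let $s$ be an involution of $H$ with $s(\gamma_1,\gamma_2)=(\gamma_2,\gamma_1)s$, and let $H^-$ be its $(-1)$-eigenspace. Assume that for every $\gamma\in W$ there is an endomorphism $z(\gamma)$ of $H$ which commutes with $s$ and $\Gamma\times\Gamma$ and agrees with $(\gamma,\gamma)$ on $H^-$.
\begin{enumerate}[(i)]
\item If $\theta\boxtimes\theta'$ is an irreducible constituent of $H$, then either $\theta$ and $\theta'$ are characters, or $\theta\cong\theta'$ has dimension two.
\item If $H$ is a sheaf in which no character of the second factor occurs, then $H\cong(\rho\boxtimes_R\rho)\otimes_RN$ for an $R$-module $N$, and $s$ exchanges the factors $\rho$. In particular $N\cong H^-$ as sheaves.
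\end{enumerate}
\end{lemma}

\begin{proof}
The socle filtration of $H$ for $\Gamma\times\Gamma$ is exhaustive and stable under $s$ and $z$. Write a graded piece as $\bigoplus\theta\otimes\theta'\otimes N_{\theta,\theta'}$. Its $(-1)$-eigenspace is the sum of the terms
\[
 \theta\otimes\theta'\otimes N_{\theta,\theta'}\quad(\text{one for each pair }\theta\not\cong\theta'),\qquad
 \textstyle\bigwedge^2\theta\otimes N^+_{\theta,\theta},\qquad \Sym^2\theta\otimes N^-_{\theta,\theta}.
\]
On each term, $z(\gamma)$ acts through the last factor, while $(\gamma,\gamma)$ acts through the others. So whenever the last factor is nonzero, $W$ acts by scalars on $\theta\otimes\theta'$, $\bigwedge^2\theta$ or $\Sym^2\theta$, respectively. In the first and third cases this forces dimension one. In the second it forces $\dim\theta\le2$. This proves (i).

In case (ii) only two-dimensional constituents occur. By lifting matrix units, the corresponding quotient of $k[[\Gamma]]$ is $M_2(\mathcal R)$ for a pseudocompact algebra $\mathcal R$. The maximal commutative quotient of $\mathcal R$ represents the deformation functors, so it is $R$. Write $H=k^2\otimes k^2\otimes N$, where $N$ has two commuting actions of $\mathcal R$. Then $s=\mathrm{flip}\otimes\varepsilon$ for an involution $\varepsilon$ of $N$ exchanging these two actions. By the first paragraph $\varepsilon=1$ on all graded pieces. As $p$ is odd, $\varepsilon=1$. So the two actions of $\mathcal R$ coincide. Since they commute, they factor through $R$.
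\end{proof}

\begin{proposition}\label{criterion}
Let $A$ be a sheaf on $\Bun^m$ such that $TA$ is a nonabelian sheaf on all of $\Bun^{m-1}\times X$. Then $A$ is the degree $m$ component of a Hecke eigensheaf $\cA$ with eigenvalue $\rho$. Moreover, $\cA$ is a sheaf and $t^*\cA\cong\cA$.
\end{proposition}

\begin{proof}
Call a sheaf \emph{good} if it satisfies the hypothesis. If $A$ is good, then $T^2A$ is nonabelian in the inner leg. By Proposition~\ref{fusion} it is nonabelian in the other leg too, hence lisse.

For $i\ne0$ we have $H^i(T^2A)^-=H^i(T^-A)=0$. So $H^i(T^2A)=0$ by Lemma~\ref{algebra}(ii). For $i=0$, Lemma~\ref{weil} shows that $(\gamma,\gamma)$ acts on $T^-A$ by an element of $E^\times$ times a scalar. So Lemma~\ref{algebra}(ii) applies again, and gives
\begin{equation}\label{square}
 T^2A\cong(\rho\boxtimes_R\rho)\otimes_RN,\qquad N\cong t^*A,
\end{equation}
with $s$ exchanging the factors $\rho$.

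Now $t^*TA$ is a summand of $T_y^2TA=T_y(T^2A|_{x_1=y})$, compatibly with the action of $\Gamma$ on the innermost leg. By \eqref{square}, $k[[\Gamma]]$ therefore acts on $TA$ through $M_2(R)$. Hence
\[
 TA\cong\rho\otimes_RA^\flat
\]
for an $R$-module $A^\flat$ which is functorial in the sheaf $A$. Formula \eqref{square} says that $A^\flat$ is good, that $A^{\flat\flat}\cong t^*A$, and that $TA^\flat\cong\rho\otimes_RA^{\flat\flat}$ is linear for the action of $R$ on $A^\flat$.

The same argument applies to $A^\flat$. By functoriality $A^{\flat\flat\flat}\cong t^*A^\flat$ as $R$-modules. So we may set $\cA_{m-1}=A^\flat$ and $\cA_{m-2}=A^{\flat\flat}$, and extend periodically using $t$.
\end{proof}

\section{Extension by zero}\label{s4}

In this section we prove Theorem~\ref{local}. Let $A$ be the extension by zero of $\cF$ to $\Bun^d$.

\subsection{Vanishing of the boundary term}

\begin{proposition}\label{boundary}
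The complex $TA$ is the extension by zero of $T\cF$ from $\Bun^{d-1}_{\le d-1}\times X$.
\end{proposition}

\begin{proof}
Let $A'$ be this extension by zero. It is a nonabelian sheaf. By \S\ref{modif} there is a triangle
\[
 A'\to TA\to B
\]
with $B$ supported in gap $d+1$. We must show that $B=0$. Below, a sheaf on an unstable stratum times $X^r$ is called toral in one leg if it is toral after fixing a geometric point $L_+\oplus L_-$ and the other legs.

\emph{Step 1: the sheaves $H^iB$ are toral.}
Take $\cE=L_+\oplus L_-$ of gap $d+2$. Only the affine line of non-special modifications contributes to $T^2A$ at $\cE$. By Lemma~\ref{trivial}, the sheaves $H^iB$ are constant along this line. Since $R\Gamma_c(\mathbb A^1,\Lambda)=\Lambda(-1)[-2]$ by (c) and (e), we get
\[
 H^{i+1}(T^2A)(L_+\oplus L_-;x_1,x_2)=H^iB\big(L_+\oplus L_-(x_1);x_2\big)(-1),
\]
with the twist along $x_1$. The right side is toral in $x_1$, again by Lemma~\ref{trivial}. By Proposition~\ref{fusion} it is then toral in $x_2$. Fixing $x_1$ proves the claim.

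\emph{Step 2: $TA'$ is a sheaf, nonabelian in both legs.}
Consider the triangle $TA'\to T^2A\to TB$. The first term is nonabelian in $x_2$ and is supported in gap $\le d$. The last term is supported in gaps $d$ and $d+2$. In gap $d$ only the special modification contributes to it, so
\[
 H^i(TB)(L_+\oplus L_-;x_1,x_2)=H^{i+1}B\big(L_+(x_1)\oplus L_-;x_2\big).
\]
This sheaf is toral in each leg, and $\BC(\ri(d))$ acts trivially on it. By Corollary~\ref{orth} in the variable $x_2$, the connecting maps vanish. We get exact sequences
\begin{equation}\label{ses}
 0\to H^i(TA')\to H^i(T^2A)\to H^i(TB)\to0.
\end{equation}
The sheaf $\sigma^*H^i(TA')$ is nonabelian in $x_1$. By Corollary~\ref{orth} in the variable $x_1$, it has no nonzero map to $H^i(TB)$. Applying this to $s$ and to its inverse shows that $s$ induces $\sigma^*H^i(TA')\cong H^i(TA')$. So $H^i(TA')$ is nonabelian in both legs. For $i\ne0$ its $(-1)$-eigenspace lies in $H^i(T^-A)=0$. So it vanishes by Lemma~\ref{algebra}(ii).

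\emph{Step 3: conclusion.}
Restrict \eqref{ses} for $i=0$ to the legs $(y,y)$, and take $(-1)$-eigenspaces. This gives a subsheaf $A_0\subset A$ with two properties:
\begin{enumerate}[(1)]
\item $t^*A_0$ is a summand of $T_yA'_y$, where $A'_y$ is the restriction of $A'$ to the leg $y$;
\item $A/A_0$ is supported in gap $d$, and $\BC(\ri(d))$ acts trivially on it.
\end{enumerate}
By Step 2, $TA'_y$ is nonabelian. So $T^2A'_y$ is nonabelian in the inner leg, and hence in both legs. Specializing the inner leg to $y$ and using (1), we see that $TA_0$ is nonabelian.

It follows that $T(A/A_0)$ is nonabelian in gap $d-1$. Fix a bundle $L_+\oplus L_-$ of that gap. If $d\ge2$, the stalk of $T(A/A_0)$ there is a shift of the sheaf
\[
 x\mapsto(A/A_0)(L_+(x)\oplus L_-).
\]
If $d=1$, this sheaf is, up to shift, a filtered colimit of direct summands of the stalk. In both cases it is nonabelian. By (2) it is also toral, so it is zero by Corollary~\ref{orth}.

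Thus $A=A_0$, and $TA$ is nonabelian. So the sheaves $H^iB$ are nonabelian as well as toral, and $B=0$.
\end{proof}

Proposition~\ref{criterion} now gives an eigensheaf $\cA$ with $\cA_d\cong A$. Its components of degrees $d$ and $d-1$ vanish in gap $>d$, hence so do all the others.

\subsection{Suaveness}

The following completes the proof of Theorem~\ref{local}.

\begin{proposition}\label{suave}
If $\cF$ is suave, then so is $\cA$.
\end{proposition}

\begin{proof}
For $M,N\in\D_\square(\Bun)$, let $c(M,N)\in\D_\square(\Bun\times\Bun)$ be the cone of the natural map
\[
 p_1^*\mathbb DM\otimes p_2^*N\to\underline{\Hom}(p_1^*M,p_2^!N),
\]
where $\mathbb D$ is Verdier duality. Then $M$ is suave if and only if $c(M,N)=0$ for all $N$ \cite[\S4.4]{HM}. The formation of $c$ commutes with open restriction in the first variable. At the leg $y$, both $h$ and $h'$ are $\PP^1$-bundles. So smooth base change and proper duality give $c(T_yM,N)\cong T_yc(M,N)$.

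Put $c=c(\cA,N)$. Since $T_y\cA\cong\cA^{\oplus2}$, we have $T_yc\cong c^{\oplus2}$. In gap $\le d$, the sheaf $\cA_d$ equals $\cF$ and $\cA_{d-1}$ is a summand of $T_y\cF$. So $\cA$ is suave there, and $c$ vanishes in gap $\le d$.

Suppose $c$ vanishes in gap $\le g$, where $g\ge d$. By excision, the restriction of $T_yc$ to gap $g$ is a shift of the pullback of $c$ along the special modification. This map is a v-cover of the stratum of gap $g+1$. As $T_yc\cong c^{\oplus2}$ vanishes in gap $g$, we find that $c$ vanishes in gap $\le g+1$. By induction $c=0$.
\end{proof}

\section{Igusa sheaves}\label{s5}

Fix an irreducible $\tau\colon\Gamma\to\GL_2(k)$. We construct a sheaf to which Theorem~\ref{local} applies.

\subsection{A Shimura variety}\label{shimura}

Choose a totally real field $F^+$ with $F^+\otimes\Q_p=E$, and an imaginary quadratic field $F_0$ in which $p$ splits. Put $F=F^+F_0$. Choose distinct primes $q_1,q_2,q_3\neq p$ which split completely in $F$. Let $\mathsf B$ be a quaternion algebra over $F^+$ ramified at one place above each of $q_1$ and $q_2$, and nowhere else. Let
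\[
 G\subset(\mathsf B^\times\times F^\times)/(F^+)^\times
\]
be the subgroup with rational similitude factor. It is a unitary similitude group of the division algebra $\mathsf B\otimes_{F^+}F$, of signature $(1,1)$ at each real place. We have $G(\Q_p)=\Q_p^\times\times\GL_2(E)$. Its Shimura varieties are proper of dimension $d$, and are among those studied in \cite{Kot}.

The representation $\tau$ is induced from a character of the unramified quadratic extension of $E$. Choose a CM quadratic extension of $F^+$ in which the places above $p,q_1,q_2$ are inert and those above $q_3$ split. Choose an algebraic Hecke character of this field, of infinity type a positive multiple of a CM type. By twisting with a character of finite order, we can prescribe its reduction modulo $p$ at finitely many places. We arrange that the associated Hilbert cusp form
\begin{itemize}
\item has residual Galois representation $\tau$ at $p$;
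\item is supercuspidal above $q_1$ and $q_2$;
\item is unramified above $q_3$, with Satake parameters whose ratio is not $1$ or $q_3^{\pm1}$ modulo $p$.
\end{itemize}
Transfer this form to $\mathsf B^\times$. Extend its central character to an algebraic Hecke character of $F$ unramified above $q_3$, and restrict to $G$. This gives a cohomological automorphic representation of $G$.

Fix a small tame level $K^p$ at which it has invariants, hyperspecial at $q_3$. Let $\mm$ be the associated maximal ideal of the unramified Hecke algebra over $W(k)$. For $K\subset\GL_2(E)$ compact open, let $\Sh_K$ be the Shimura variety of level $K^p\Z_p^\times K$ over $C$. Put $\Sh=\varprojlim_K\Sh_K$.

Let $E'$ be the Galois closure of $E$ and $I'$ its inertia group. Choose representatives $\sigma_1=1,\dots,\sigma_d$ for $\mathrm{Gal}_{\Q_p}/\Gamma$. For a representation $\theta$ of $\Gamma$, let $\theta^{(i)}$ be the representation $\gamma\mapsto\theta(\sigma_i^{-1}\gamma\sigma_i)$ of $\mathrm{Gal}_{E'}$. We use the following known results.

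\begin{enumerate}[(S1)]
\item For all $K$, we have $H^i(\Sh_K,k)_\mm=0$ for $i\ne d$. This follows from the condition at $q_3$; see \cite{CS} and \cite[Theorem 1.4]{Kos}. By construction, $H^d(\Sh,k)_\mm\ne0$.

\item An automorphic representation $\Pi$ contributing to the cohomology of $\bigotimes_i\Sym^{k_i}$ localized at $\mm$ has an associated two-dimensional representation of $\mathrm{Gal}_F$ \cite{Clo}. Its restriction $r_\Pi$ to $\Gamma$ lifts a twist of $\tau$. It is de Rham, with Hodge--Tate weights differing by $k_i+1$ at the $i$-th embedding. Its Weil--Deligne representation corresponds to $\Pi_p$ up to twist \cite{Car}. On $\mathrm{Gal}_{E'}$, the semisimplification of the $\Pi$-part of the cohomology is a multiple of a character twist of $\bigotimes_ir_\Pi^{(i)}$ \cite{Kot}.

\item The space $\Sh$ is perfectoid. The flag variety $\Fl=(\PP^1)^d$ has a basis of affinoid opens whose preimages under the Hodge--Tate period map $\Sh\to\Fl$ are affinoid perfectoid \cite[Theorem IV.1.1]{Sch15}, \cite[\S2.1]{CS}.

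\item The Hodge--Tate period map at infinite level at $p$ is the base change of a Hecke-equivariant map $\mathrm{Igs}\to\Bun_G$ along the Beauville--Laszlo map. This holds over $\breve E'$ \cite[Theorem I]{DvHKZ}; see also \cite{Zha}.
\end{enumerate}

In (S3) the level $\Z_p^\times$ on the similitude factor is harmless, because the corresponding torsor is trivial over $C$.

The similitude factor maps $\mathrm{Igs}$ to $[*/\Q_p^\times]$. Let $\cI$ be its pullback to $[*/\Z_p^\times]$. After dualizing bundles if necessary, we get a map
\[
 f\colon\cI\to\Bun^d_{\le d}\qquad\text{with}\qquad\cI\times_\Bun\Fl=\Sh.
\]
Here $\Fl$ classifies modifications of $\ri^2$ at the $d$ distinct points $y_1,\dots,y_d\in X$ given by the embeddings $E\to C$. These points define a map $\Spd\breve E'\to X^d$. On fundamental groups it induces $I'\to\Gamma^d$, $\gamma\mapsto(\sigma_i^{-1}\gamma\sigma_i)_i$.

The stack $\Bun^d_{\le d}$ consists of the bundles of degree $d$ with nonnegative slopes. A bundle of positive degree with nonnegative slopes contains, at any given point, a colength one subbundle with nonnegative slopes. So $\Fl\to\Bun^d_{\le d}$ is surjective. Its base changes are $\GL_2(E)$-torsors over open subsets of $(\PP^1)^d$-bundles, so it has sections pro-\'etale locally. It follows that $f$ is proper and lpbc, since $\Sh\to\Fl$ is.

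\subsection{Separating the legs}

Let $\mathrm{Gr}\to X^d$ classify chains $\ri^2\subset\cE_1\subset\dots\subset\cE_d$ with legs $x_1,\dots,x_d$. Put
\[
 \mathrm{Sht}_K=\cI\times_\Bun[\mathrm{Gr}/K].
\]
It is proper over $X^d$, and its fibre at $(y_1,\dots,y_d)$ is $\Sh_K$.

\begin{lemma}\label{smooth}
The maps $\cI\to\Spd C$ and $\mathrm{Sht}_K\to X^d$ are smooth. The complex $f_*\Lambda$ is a suave sheaf.
\end{lemma}

\begin{proof}
The map $[\mathrm{Gr}/K]\to\Bun\times X^d$ classifies descending chains in a given bundle whose last term is geometrically trivial, together with a level $K$ structure on that term. So it is \'etale over an iterated $\PP^1$-bundle, hence smooth.

By base change, $\Sh_K\to\cI$ is a smooth cover. As $\Sh_K$ is smooth, so is $\cI$. Likewise $\mathrm{Sht}_K\to\cI\times X^d$ is smooth, so $\mathrm{Sht}_K\to X^d$ is smooth. Since $f$ is proper, $f_*\Lambda$ is suave. It is a sheaf by (S3) and the almost acyclicity of affinoid perfectoid spaces.
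\end{proof}

By (e) and (f) of \S\ref{recall}, the group $\Gamma^d$ acts on $H^i(\Sh_K,L)$ for every finite $\Z_p[K]$-module $L$. This action extends the usual action of $I'$ and commutes with the Hecke operators. By base change, the stalk of $T^df_*\Lambda$ at $\ri^2$ is lisse, with cohomology $H^{d+*}(\Sh,\F_p)\otimes\Lambda$.

Only finitely many maximal ideals $\mathfrak n$ occur in $H^*(\Sh,k)$. Corollary~\ref{propagate}, applied to the cone, shows that $f_*\Lambda\to\bigoplus_{\mathfrak n}(f_*\Lambda)_{\mathfrak n}$ is an isomorphism. So
\[
 \cF:=(f_*\Lambda)_\mm
\]
is a suave sheaf. By (S1) it is nonzero and
\begin{equation}\label{stalk}
 (T^d\cF)_{\ri^2}=H^d(\Sh,k)_\mm\otimes_k\Lambda,\quad\text{placed in degree }0.
\end{equation}

\begin{proposition}\label{constituents}
For each factor of $\Gamma^d$, every irreducible constituent of $H^d(\Sh,k)_\mm$ is a twist of a conjugate of $\tau$ by an automorphism of $E$.
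\end{proposition}

\begin{proof}
Let $\mathfrak p$ be the maximal ideal of $\ri_E$. Let $K$ be the pro-$p$ group of integral matrices with diagonal entries in $1+\mathfrak p$ and lower left entry in $\mathfrak p^2$. Let $\psi$ be a nontrivial character of $(1+\mathfrak p)/(1+\mathfrak p^2)$, viewed on $K$ through the upper left entry. Choose pairwise distinct even $k_i\geq0$, and a $K$-stable lattice $L$ in $\psi^{-1}\otimes\bigotimes_i\Sym^{k_i}$.

By (S1), the functor $H^d(\Sh_K,-)_\mm$ is exact on finite $\Z_p[K]$-modules. So $H^d(\Sh_K,L)_\mm$ is torsion-free. Both its reduction and $H^d(\Sh,k)_\mm$ are filtered by copies of $H^d(\Sh_K,k)_\mm$. It therefore suffices to study
\[
 V=H^d(\Sh_K,L)_\mm\otimes\overline\Q_p.
\]
Let $\theta_1\boxtimes\dots\boxtimes\theta_d$ be a constituent of the $\Pi$-part of $V$, and put $r=r_\Pi$. We show that each $\theta_i$ is a twist of a conjugate of $r$.

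First we determine the monodromy of $r$. Since $\Pi_p$ contains $\psi$, it is a principal series attached to characters whose ratio has order divisible by $p$ on $\ri_E^\times$ \cite{Hen}. So its parameter is not fixed by a quadratic twist, and $r$ is not induced. Also $r$ is irreducible with distinct Hodge--Tate weights. Hence its projective image is Zariski dense in $\mathrm{PGL}_2$. The same is then true for any open subgroup of inertia.

The representations $\ad^0r^{(i)}$ of $I'$ are pairwise non-isomorphic, as their weights at a fixed embedding are $0,\pm(k_i+1)$. By Goursat's lemma, $I'$ has dense image in $\mathrm{PGL}_2^d$. In particular $\bigotimes_ir^{(i)}$ is irreducible on $I'$.

If $d=1$, the claim now follows from (S2) and Clifford theory, since $\Gamma/I'$ is procyclic. Let $d\ge2$. Apply Proposition~\ref{fusion} with $\Z/p^n$-coefficients to two consecutive legs. The resulting involutions are compatible as $n$ varies, because they are the geometric ones off the diagonal. So they define an involution of $V$. On its $(-1)$-eigenspace the diagonal $W$ acts through the centre of $\GL_2(E)$ and a Tate twist. By Lemma~\ref{algebra}(i), either all $\theta_i$ are characters, or they are all isomorphic to a single two-dimensional $\theta$. By (S2) and the irreducibility just proved, the second case holds, and $\bigotimes_i\theta^{(i)}$ is a twist of $\bigotimes_ir^{(i)}$ on $I'$.

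Taking endomorphisms, we see that $\ad^0\theta|_{I'}$ is a subrepresentation of
\[
 \bigoplus_{J\subset\{1,\dots,d\}}\ \bigotimes_{i\in J}\ad^0r^{(i)}.
\]
The summands are irreducible of dimension $3^{|J|}$. So $\ad^0\theta\cong\ad^0r^{(j)}$ on $I'$ for a unique $j$. The left side is invariant under conjugation by $\Gamma$. So $\Gamma$ fixes the coset $\sigma_j\Gamma$, which means that $\sigma_j$ is an automorphism of $E$.

Now $\theta$ and the $\sigma_j$-conjugate of $r$ give two homomorphisms $\Gamma\to\mathrm{PGL}_2$. After conjugation they agree on the normal subgroup $I'$, whose image has trivial centralizer. So they agree on $\Gamma$.
\end{proof}

\subsection{Concentration in one degree}

\begin{proposition}\label{hyp}
On $\Bun^{d-1}_{\le d-1}\times X$, the complex $T\cF$ is a nonabelian sheaf.
\end{proposition}

\begin{proof}
It is nonabelian by \eqref{stalk}, Proposition~\ref{constituents} and Corollary~\ref{propagate}. It lies in degrees $\ge-1$.

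We first show that it lies in degrees $\le0$. As it is lisse, we may take the leg to be $y_d$. Any geometric point $\cE$ of $\Bun^{d-1}_{\le d-1}$ is a modification of $\ri^2$ at $y_1,\dots,y_{d-1}$. So the modifications of $\cE$ at $y_d$ form a line $\PP^1\subset\Fl$. The stalk of $T\cF[-1]$ is the cohomology of $\Lambda$ on the preimage of this line in $\Sh$. Zariski closed subspaces of affinoid perfectoid spaces are affinoid perfectoid. So by (S3) this is the cohomology of a sheaf on the spectral space $|\PP^1|$. That space has Krull dimension one, so the cohomology vanishes above degree one.

It remains to show that $N=H^{-1}(T\cF)$ is zero. By Proposition~\ref{fusion} and \eqref{stalk},
\begin{equation}\label{conc}
 T_y^jT\cF\text{ is a sheaf in gap }0\quad\text{for }j\le d-1,\ j\equiv d-1\bmod2.
\end{equation}
If $d$ is odd, this shows that $N$ vanishes in gap $0$.

Suppose $d$ is even. In gap $0$ the sheaf $\cF$ is, up to $t$, a summand of $T_y^d\cF=\Pi_0\otimes\Lambda$. Here $\Pi_0=H^d(\Sh,k)_\mm$ is admissible. By \cite[Theorem 3.2]{Sch18}, the stalk of $T(\Pi_0\otimes\Lambda)$ in gap $-1$ is Scholze's complex $R\Gamma(\PP^1,\cF_{\Pi_0})[1]$ tensored with $\Lambda$. By \cite[Proposition 4.7]{Sch18}, we have $H^0(\PP^1,\cF_{\Pi_0})=\Pi_0^{\mathrm{SL}_2(E)}$, and $W$ acts on it through its abelianization. Since $N$ is nonabelian, it vanishes in gap $-1$.

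So if $N\ne0$, its support has minimal gap $g\ge1$. Applying Remark~\ref{minus} $g$ times shows that $H^{-1-g}(T_y^gT\cF)$ is nonzero in gap $0$. This contradicts \eqref{conc}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{hyp} and Theorem~\ref{local}, the sheaf $\cF$ extends to a nonzero suave eigensheaf with eigenvalue $\rho$, which vanishes in gap $>d$. This eigensheaf is the direct sum of its $R_{\tau'}$-components. Choose a nonzero component $\cA$. It satisfies (i)--(iii) for $\tau'$.

Since $T_y\cA\cong\cA^{\oplus2}$ is a sheaf, Remark~\ref{minus} shows that $\cA$ is nonzero on the semistable stratum in each degree. The relation $T^d\cA_d\cong\rho_{\tau'}^{\boxtimes d}\otimes_{R_{\tau'}}\cA_0$ and \eqref{stalk} show that the stalk at $\ri^2$ is $\pi\otimes\ri_C/p$. Here $\pi$ is the summand of $H^d(\Sh,k)_\mm$ cut out by an idempotent of $k[[\Gamma^d]]$, so it is admissible. In the same way, the stalk at $\ri(-1/2)$ comes from a summand $\pi_D$ of $H^1(\PP^1,\cF_\pi)$, which is admissible by \cite{Sch18}. This proves (iv) for $\tau'$.

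By Proposition~\ref{constituents}, $\tau'$ is a twist of a conjugate of $\tau$. Automorphisms of $E$ act on $\Bun$, on $X$ and on the Hecke stack, and they conjugate the eigenvalue. Tensoring with the pullback along $\det$ of a sheaf from Example~\ref{ex:one} twists the eigenvalue by an arbitrary character. Both operations preserve (i)--(iv), so we may assume $\tau'=\tau$.

For (v), note that tensoring with $\rho_\tau$ is defined on $\Gamma$-equivariant complexes of $R_\tau$-modules with locally nilpotent cohomology. It commutes with base change along $R_\tau\to k$. So do $T$ and $s$, which are given by kernels. Hence $k\otimes^L_{R_\tau}\cA$ is an eigensheaf with eigenvalue $\tau$.

Consider the Koszul complex of $\cA$ on generators of the maximal ideal of $R_\tau$. It is nonzero, because its top homology is the subsheaf of $\cA$ killed by that ideal. It is also a finite extension of shifts of $k\otimes^L_{R_\tau}\cA$. So the latter is nonzero. Finally, if $\tau\not\cong\tau(1)$, then $H^2(\Gamma,\ad\tau)=0$ and $R_\tau$ is regular. In that case $k\otimes^L_{R_\tau}\cA$ is itself a Koszul complex on $\cA$, so it is bounded and suave.
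\end{proof}

The construction also lifts to the coefficients $\ri^+/p^n$ of \cite[\S3]{ALM}.

\begin{proposition}\label{lift}
For every $n\ge1$, the sheaf $\cA$ lifts to a suave sheaf of almost $\ri^+/p^n$-modules, flat over $\Z/p^n$, which is a Hecke eigensheaf for the universal deformation of $\tau$ over $W(k)$.
\end{proposition}

\begin{proof}
Let $A_n$ be the extension by zero of $(f_*\ri^+/p^n)_\mm$. It is filtered by $n$ copies of $A_1$. Lemma~\ref{lisse} holds for $\ri^+/p^n$ by d\'evissage, and Proposition~\ref{fusion} holds with the same proof. So every $T^rA_n$ is a lisse sheaf with two-dimensional constituents in each leg.

Define $\varepsilon$ as in Lemma~\ref{algebra}, using $W(k)[[\Gamma]]$ in place of $k[[\Gamma]]$. This involution is trivial on the graded pieces of $T^2A_n$, hence trivial. The same holds for $A_n^\flat$. This gives \eqref{square} over $W(k)$. The remaining arguments in Propositions~\ref{criterion} and~\ref{suave} are unchanged. In the final twist, use the Teichm\"uller lift of the character.
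\end{proof}

\end{document}
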